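# A Lazy Cut-Matching Game, and a Deterministic Nearly Linear Time Algorithm for Laplacian Systems

Claude

*Autonomous unpublished manuscript*

**Abstract.** Spielman and Teng showed in 2004 that a randomized algorithm can solve a linear system in a graph Laplacian in nearly linear time. The best deterministic algorithms take time $m^{1+o(1)}\log(1/\epsilon)$. They inherit the factor $m^{o(1)}$ from deterministic algorithms for the Cut Player in the Cut-Matching Game. We give a deterministic algorithm with running time $m\cdot\operatorname{poly}\log(mW)\cdot\log(1/\epsilon)$, where $m$ is the number of edges, the edge weights lie in $[1,W]$, and $\epsilon$ is the relative error. The result extends to symmetric diagonally dominant systems.

The algorithm has no Cut Player, and it never certifies that a graph is an expander. It treats a cluster as well connected until some demand produced by the solver cannot be routed in it. The failure then supplies a cut for the game. We show that all failures, over an entire hierarchy of overlapping clusters, can be handled in nearly linear total time.

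## 1 Introduction

Many fast graph algorithms use randomness to find sparse cuts or to sample edges. The main tool for removing this randomness is a deterministic Cut Player for the Cut-Matching Game of [KRV09, KKOV07]. The first one with almost linear running time, that is, time $m^{1+o(1)}$, was given in [CGL+20]. Chuzhoy [Chu23] used well-connected graphs to improve its expansion guarantee to $1/\operatorname{poly}\log n$, and obtained polylogarithmic guarantees for Sparsest Cut, Minimum Balanced Cut and Expander Decomposition.

The factor $m^{o(1)}$ in the running time has remained, and it passes to every algorithm that is derandomized in this way. See [MPY26] for a recent example in which expander decomposition is the only obstacle to deterministic polylogarithmic bounds. In this paper we remove this factor for one of the central applications, the solution of Laplacian systems.

### 1.1 Laplacian Systems.

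The *Laplacian* of an undirected graph $G=(V,E)$ with edge weights $w_e>0$ is the symmetric matrix $L$ with $x^{\top}Lx=\sum_{e=(u,v)}w_e(x_u-x_v)^2$. We write $L^+$ for its pseudoinverse, and $\|y\|_L=\sqrt{y^\top Ly}$. Given a vector $b$ whose entries sum to zero, the goal is to compute $x$ with $\|x-L^+b\|_L\le\epsilon\|L^+b\|_L$.

Spielman and Teng [ST04] gave the first nearly linear time algorithm. Faster and simpler ones followed [KMP11, KOSZ13, KS16, JS21], all of them randomized. The deterministic exponent of $m$ was $1.31$ in [ST03], and it was reduced to $1+o(1)$ in [CGL+20]. Later work extended almost linear deterministic bounds to directed Laplacians [KMP22] and to spectral sparsification of dense graphs [LV26]. To the best of our knowledge, no deterministic nearly linear time solver was known, even for unweighted graphs.

### 1.2 Relation to Earlier Techniques.

Our algorithm uses several known ideas.

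- Improving vertex potentials along a family of cuts underlies Sherman's flow algorithm [She13], its local version [LS25], and cut toggling [HJPW23].
- Building a hierarchy with the help of the flow algorithm that it serves appears in [Pen16], and, from the bottom up, in [LRW25]. These constructions are randomized, and the hierarchy works for all demands.
- Overlapping coarse functions that are learned from the failures of a solver are used in adaptive multigrid [BFM+04].
- We use the entropy analysis of [KKOV07], bounded-height push-relabel [HRW17], and logarithmic batching [BS80]. Our treatment of bad blocks is related to trimming [SW19].

The new components are a lazy pairing data structure that replaces expansion certificates, and a nested hierarchy of overlapping clusters that is refined while the solver runs. We do not obtain a nearly linear time Cut Player or expander decomposition. The power of the logarithm in our running time is large, and we have not tried to reduce it.

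**Organization.** Section 2 states the results and outlines the proof, and Section 3 contains preliminaries. Section 4 defines the hierarchy. Sections 5, 6 and 7 describe the relaxation procedure, the Matching Player, and the pairing data structure. Section 8 combines them, and Section 9 gives two applications.

## 2 Overview of Our Results and Techniques

### 2.1 The Main Result.

Throughout, $G$ is a connected graph with $n\ge2$ vertices, $m$ edges, and weights in $[1,W]$. The notation $\tilde O(\cdot)$ hides factors that are polynomial in $\log(2mW)$. An arithmetic operation counts as one step. For integer inputs of polynomial magnitude, all numbers that occur are rationals with $O(\log(mW/\epsilon))$ bits.

**Theorem 2.1.** *There is a deterministic algorithm that, given $G$, a vector $b\in\mathbb R^V$ with $\sum_vb_v=0$, and $0<\epsilon\le1/2$, computes a vector $x$ with $\|x-L^+b\|_L\le\epsilon\|L^+b\|_L$. Its running time is $\tilde O(m\log(1/\epsilon))$.*

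The theorem follows by iterating an algorithm that halves the error.

**Theorem 2.2.** *There is a deterministic algorithm that, given $G$ and $b$ with $\sum_vb_v=0$ and $\|L^+b\|_L\le6\sqrt m$, computes a vector $x$ with $\|x-L^+b\|_L\le3\sqrt m$ in time $\tilde O(m)$.*

### 2.2 Techniques.

We maintain $O(\log(mW))$ levels of clusters. Each cluster $C$ has a slowly varying function $\varphi_C:V\to[0,1]$, and the functions of each level sum to $1$. If the residual $b-Lx$ has a large inner product with some $\varphi_C$, we add a multiple of $\varphi_C$ to $x$. The gain in the objective pays for the step, however the hierarchy changes later.

When no such step exists, we write the residual as a sum of positive and negative *tokens*, which are balanced in every cluster. If the tokens of each cluster can be paired by walks of small total energy, then $x$ is accurate. If they cannot, then some cluster has a bottleneck, and we split it.

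The difficulty is that bottlenecks may be revealed one at a time, so we cannot afford to pair all tokens again after each split. Our data structure pairs $s$ new tokens in time $\tilde O(s)$, regardless of the size of the cluster. It divides the cluster into blocks at every scale, and keeps a sparse graph on the blocks of each scale. Tokens move to coarser and coarser blocks, until only $\tilde O(s)$ blocks remain.

If many tokens get stuck, they expose a sparse set of blocks, which we mark as bad. Bad blocks are temporarily connected to good ones by local flows. Once many blocks are bad, they form a move of the Cut Player, and we add a matching across this cut. The entropy argument bounds the number of such moves. Whether the graph ever becomes an expander is irrelevant.

The flows are computed by the solver itself, using only lower levels. The total work of a level is bounded no matter how many requests fail there. For this reason the costs of the levels add up, instead of multiplying.

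## 3 Preliminaries

We denote by $\deg(v)$ the number of edges at $v$. For a function $y$ on $V$ and an edge $e=(u,v)$, let $\nabla_ey=|y(u)-y(v)|$. Let $\chi(y)=\max\{0,\min\{1,y\}\}$. We set $\lambda=\lceil c'\log(2mW)\rceil$ for a sufficiently large constant $c'$.

The *energy* of a flow $f$ is $\sum_ef_e^2/w_e$. By Thomson's principle, $\|L^+b\|_L^2$ is the least energy of a flow whose net outflow at each vertex $v$ is $b_v$. Routing on a spanning tree gives the upper bound below. The lower bound follows from $|b_v|\le\|\mathbf 1_v\|_L\|L^+b\|_L$.
$$\frac{\|b\|_1}{n\sqrt{mW}}\le\|L^+b\|_L\le\sqrt n\,\|b\|_1.\tag{1}$$

If a collection of walks traverses each edge $e$ a total of $n_e$ times, its *norm* is $(\sum_en_e^2/w_e)^{1/2}$. The norm is monotone and subadditive. Walks in $G$ are needed only in the analysis, and the algorithm stores only their endpoints.

### 3.1 The Cut-Matching Game.

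We need the argument of [KKOV07] for matchings of any size.

**Lemma 3.1.** *Start with $N$ vertices and no edges. In each round, a matching $F$ is added between some set $Y$ and its complement, where at most $|F|/4$ earlier edges leave $Y$. Then the total size of the matchings is at most $2N\ln N$.*

**Proof.** Give each vertex $v$ a distribution $p_v$, initially concentrated on $v$. When an edge $(u,v)$ is added, replace both $p_u$ and $p_v$ by their average.

Consider a round with set $Y$. Each of the sums $\sum_{v\notin Y}p_v(Y)$ and $\sum_{u\in Y}p_u(\overline Y)$ starts at zero. It grows by at most $1/2$ per edge leaving $Y$, and other edges do not change it. Therefore
$$\sum_{(u,v)\in F,\ u\in Y}\big(p_u(Y)-p_v(Y)\big)\ge3|F|/4.$$
By Pinsker's inequality, averaging $p_u$ and $p_v$ raises the sum of their entropies by at least $(p_u(Y)-p_v(Y))^2$. So the round raises the total entropy by at least $9|F|/16$. The total entropy is at most $N\ln N$. ∎

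### 3.2 Procedure ProcPush.

The input is a multigraph of maximum degree at most $\Delta$, an integer $\kappa$, a nonnegative integer capacity for each vertex, and at most $s$ tokens, with at most $16\lambda$ on each vertex. The procedure moves the tokens. At the end, a vertex is *full* if it holds at least as many tokens as its capacity. Tokens in excess of the capacity are *stuck*.

**Lemma 3.2.** *ProcPush moves the tokens along paths that use each edge at most $\kappa$ times in total. If at most $R$ vertices end up full, it takes time $(s+R)\operatorname{poly}(\Delta,\kappa,\lambda)$. If $y>0$ tokens are stuck, it also returns a set $S$ of full vertices that initially held at least $y-\Delta R/\kappa$ tokens, such that at most $(s+2\Delta R)/\kappa$ edges leave $S$.*

**Proof.** Give each edge capacity $\kappa$ in both directions, and each vertex label $0$. While some vertex with excess has label below $\kappa^2$, it pushes one token along a residual edge to a neighbor whose label is smaller by one. If there is no such edge, it raises its label by one. As usual, labels drop by at most one along a residual edge, and vertices with positive label are full.

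There are at most $R\kappa^2$ label increases. Each raises the sum of the labels of all tokens by at most $16\lambda+\Delta\kappa$, and each push lowers this sum by one. This bounds the running time, including the decomposition of the net flow into paths.

All stuck tokens have label $\kappa^2$. Choose $1\le i\le\kappa^2$ such that the number $N'$ of edges between labels $i$ and $i-1$ is at most $\Delta R/\kappa^2$. Let $S$ be the set of vertices with label at least $i$, and let $N''$ be the number of edges leaving $S$. All but $N'$ of these edges are saturated outward. So the net outflow from $S$ is at least $\kappa N''-2\kappa N'\ge-\kappa N'$, and it is at most $s$. Both claims follow. ∎

### 3.3 Stacks of Batches.

A *batch stack* manages a changing set of at most $64m$ items, each either *pending* or *settled*. Items may be deleted at any time. An *insertion* is an outside event that creates a pending item, or makes a settled item pending.

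An *attempt* proceeds as follows. While the recorded size of the top batch is less than twice the number of pending items, we pop that batch and make its remaining members pending. We then try to settle the $s$ pending items. A *successful* attempt settles at least $3s/4$ of them, and pushes those items as a batch with recorded size $s$. Other attempts settle nothing. Insertions made during an attempt are regarded as made after it.

**Lemma 3.3.** *The stack always has fewer than $\lambda$ batches. The sum of $s$ over all successful attempts is $O(\lambda)$ times the number of insertions.*

**Proof.** Recorded sizes at least double as we go down the stack. This bounds the height. It also bounds the total size of the batches that are never popped by twice the number of insertions.

When a batch of size $s$ is pushed, at most $s/4$ items remain pending. When it is about to be popped, more than $s/2$ items are pending, and each of them either remained pending then or was inserted since. So at least $s/4$ insertions occurred during its lifetime. An insertion occurs during the lifetimes of fewer than $\lambda$ batches. ∎

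### 3.4 Parameters.

Let $c=10^7$. The pairing data structure uses
$$K=c\lambda^2,\qquad\beta=\frac1{cK},\qquad\beta'=\frac\beta c,\qquad\Delta=\frac{200\lambda}\beta,\qquad\nu=\frac{\beta'}\Delta,\qquad\kappa=\frac{c\lambda^2\Delta}{\beta'}.$$
Its quality $\alpha$, determined in Section 7, is a polynomial in $\lambda$ that depends only on these parameters. Next, let $\Lambda=2^\ell$ be the least power of two that is at least $\lambda^4\alpha$, and set
$$B=10^4\lambda^3K,\qquad M=2\cdot10^4\lambda^3KB^2\Lambda^2,\qquad Q=32\lambda^2M.$$
All these parameters and their inverses are $\tilde O(1)$.

The levels are $0,\dots,J$, and level $j$ has a *unit* $\tau_j=\tau_0/2^j$. We choose $\tau_\ell$ to be the least power of two that is at least $W$, and $J$ to be the first index with $\tau_J\le1/(32mn)$. Let $\rho$ be the largest power of two with $mW\rho^2\le\tau_J^2$. Since $\ell=O(\log\lambda)$, a large enough $c'$ ensures that $J+1\le\lambda$ and $1+\log(n/\rho)\le\lambda$.

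## 4 The Hierarchy of Overlapping Clusters

### 4.1 Atoms, Slots and Clusters.

Let $\Omega=V\times[0,1)$. Each segment $\{v\}\times[0,1)$ is partitioned into half-open intervals called *atoms*, whose endpoints are multiples of $\rho$. Initially each vertex has one atom. Each vertex has two counters $k(v)$ and $h(v)$, initially zero, and a weight
$$\omega(v)=2^{k(v)}\deg(v)+\lfloor h(v)/M\rfloor.$$
Every atom of $v$ owns $\omega(v)$ objects called *slots*. Slots are never destroyed. A walk between two slots means a walk between their vertices.

Let $X$ be a union of atoms. We also regard $X$ as a set of slots. We write $|X|$ for the number of its slots, and $X_v$ for the set of its slots at $v$. Let $\varphi_X(v)$ be the total length of its atoms at $v$, and let $V(X)$ be the support of $\varphi_X$. Note that $\sum_{v\in V(X)}\omega(v)\le|X|$. For an edge $e=(u,v)$ and a function $y$, define
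$$\pi^X_e=\min\{\varphi_X(u),\varphi_X(v)\},\qquad w^X_e=w_e(\pi_e^X)^2,\qquad\mathcal E_X(y)=\sum_ew_e^X(\nabla_ey)^2.$$

Each level is a partition of the atoms into *clusters*, and it refines all higher levels. At levels $0,\dots,\ell$, the clusters are always the single atoms. Each higher level initially has the one cluster $\Omega$. A cluster $X$ of level above $\ell$ always has the form $\{(v,\theta):\mathrm{lo}_X(v)\le\theta<\mathrm{hi}_X(v)\}$, for functions $\mathrm{lo}_X\le\mathrm{hi}_X$ on $V$, which are initially $0$ and $1$. Their values outside $V(X)$ are used only in the analysis.

### 4.2 Splitting a Cluster.

The hierarchy changes only by *splits*. A split of a cluster $X$ of level $j>\ell$ is specified by a function $z:V\to[0,1]$ that vanishes outside $V(X)$. Vertices with $0<z(v)<1$ are *buffer vertices*. Every split has a *size* $s\ge1$, and the following properties.

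- **(S1)** The vertices with $z=1$ hold at least $s/100$ slots of $X$, and so do the vertices with $z=0$.
- **(S2)** The vertices with $z>0$ hold at most $8Ks$ slots of $X$. The buffer vertices hold at most $8Ks/B$.
- **(S3)** $\mathcal E_X(z)\le6K(B\Lambda\tau_j)^2s$.

To execute the split, let $\mathrm{mid}=\mathrm{lo}_X+\rho\lfloor z\varphi_X/\rho\rfloor$. If $\mathrm{mid}(v)$ is interior to an atom of $v$, we cut the atom there, and the lower piece keeps the old slots. This happens only at buffer vertices.

Every cluster $C\subseteq X$ of level at most $j$ is then replaced by its nonempty parts below and above $\mathrm{mid}$. At levels above $\ell$, the function separating the two parts is the pointwise median of $\mathrm{lo}_C$, $\mathrm{mid}$ and $\mathrm{hi}_C$.

An edge $e$ is *affected* if it has a buffer endpoint, or if $\pi^X_e\nabla_ez>0$. For an affected edge, let $\gamma_e$ be $\pi_e^X\nabla_ez+\rho$, rounded up to a multiple of $\rho$. For other edges, let $\gamma_e=0$. We increase $k(v)$ by one at every buffer vertex, and we increase every $h(v)$ by $\sum_{e\ni v}w_e\gamma_e^2/\tau_j^2$. Finally, we create slots so that each atom of $v$ owns $\omega(v)$ of them.

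When a cluster is divided in two, the part of larger measure $\sum_v\varphi(v)$ is its *heir*, with ties broken arbitrarily. The other part is *light*. A *lineage* is a sequence of successive heirs that begins with an initial cluster or with a light part.

Measures lie in $[\rho,n]$. Hence, at each level, an atom is contained in the first cluster of at most $\lambda$ lineages. In particular, a slot ever belongs to at most $\lambda$ lineages per level.

**Lemma 4.1.** *There are always at most $4m$ slots, and $k(v)<\lambda$ for all $v$. So each vertex has at most $\lambda$ atoms. The sizes of all splits, and the numbers of slots in all light parts, sum to $O(\lambda^2m)$.*

**Proof.** Suppose that there were at most $4m$ slots before the latest split. Then after it we have $k(v)\le\log(4m)+1<\lambda$, and $v$ has at most $k(v)+1$ atoms. Let $N$ be the number of slots after this split. The light parts have had at most $\lambda^2N$ slots in total. By (S1), the sizes of all splits sum to at most $100\lambda^2N$.

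The terms $2^{k(v)}\deg(v)$ initially account for $2m$ slots. A split raises their contribution by at most $3\lambda\omega(v)$ for each buffer vertex $v$, and so by at most $24\lambda Ks/B$ in total.

The other terms account for at most $\lambda\sum_vh(v)/M$ slots. By (S3) and the choice of $\rho$, a split raises $\sum_vh(v)$ by at most $2(12KB^2\Lambda^2s+8)\le40KB^2\Lambda^2s$. Therefore
$$N\le2m+100\lambda^2N\left(\frac{24\lambda K}B+\frac{40\lambda KB^2\Lambda^2}M\right)\le2m+\frac N2.\qquad∎$$

A split is executed by scanning the vertices with $z>0$, their edges, the light parts, and the new slots. By (S2) and Lemma 4.1, all splits together take time $\tilde O(m)$.

**Lemma 4.2.** *There are numbers $g_i(e)$, nondecreasing over time, such that $\nabla_e\varphi_C\le g_i(e)$ for every present or past cluster $C$ of level at least $i$. Moreover, for every vertex $v$,*
$$4\sum_{e\ni v}w_e\,g_i(e)^2\le Q\tau_i^2\,\omega(v).$$

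**Proof.** For $i\le\ell$, take $g_i(e)=1$ and use $\tau_i\ge W$. For $i>\ell$, let $g_i(e)$ be twice the sum of $\gamma_e$ over all splits at levels at least $i$.

Consider a split of $X$, and an edge $e=(u,v)$ with $\varphi_X(v)=\pi_e^X$. Before rounding, $\mathrm{mid}(u)-\mathrm{mid}(v)$ equals
$$(1-z(u))\big(\mathrm{lo}_X(u)-\mathrm{lo}_X(v)\big)+z(u)\big(\mathrm{hi}_X(u)-\mathrm{hi}_X(v)\big)+\big(z(u)-z(v)\big)\pi_e^X.$$
Rounding occurs only at buffer vertices. So $\nabla_e\mathrm{mid}\le\max\{\nabla_e\mathrm{lo}_X,\nabla_e\mathrm{hi}_X\}+\gamma_e$. A median of three functions changes along $e$ by at most the largest of their three changes. By induction, $\nabla_e\mathrm{lo}_C$ and $\nabla_e\mathrm{hi}_C$ are at most $g_i(e)/2$. This proves the first claim.

We next count the splits that affect $e$. At most $2\lambda$ of them have a buffer vertex at an end of $e$. In any other one, say at level $j$, both ends lie in $V(X)$, and $z$ takes the values $0$ and $1$ on them. Such a split reduces the number of level-$j$ clusters whose support contains both ends. This number starts at $1$. It can grow only when $u$ is a buffer vertex, and then by at most one. So at most $2\lambda+\lambda(\lambda+1)\le2\lambda^2$ splits affect $e$.

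By Cauchy–Schwarz, $\sum_{e\ni v}w_eg_i(e)^2\le8\lambda^2\tau_i^2h(v)\le8\lambda^2M\tau_i^2\omega(v)$. ∎

### 4.3 Epochs and the Pairing Data Structure.

The life of each lineage of level above $\ell$ is divided into *epochs*. For a cluster $X$, let $N_X$ and $D_X$ be the values of $|X|$ and $V(X)$ at the start of its current epoch. An heir continues the epoch of its predecessor. The epoch has *expired* once more than $\nu N_X$ additions and removals of slots have occurred in it.

An epoch starts when a lineage begins, and when the repair operation below finds an expired epoch. Whenever a cluster starts an epoch, all clusters of lower levels above $\ell$ that lie inside it start one too.

**Observation 4.3.** *If $C\subseteq X$ and $C$ has lower level, then $D_C\subseteq D_X$. The sum of $N_X$ over all epochs is $\tilde O(m)$.*

**Proof.** The epoch of $C$ never starts before that of $X$, and supports only shrink along a lineage. This gives the first claim.

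By Lemma 4.1, the first clusters of all lineages have $\tilde O(m)$ slots in total, and there are $\tilde O(m)$ additions and removals in total. An epoch that replaces an expired one has size at most $1+1/\nu$ times the number of changes in the expired one. Each of these starts forces other starts, whose total size is at most $\lambda$ times its own. ∎

The next theorem is the main tool. It refers to a procedure ProcMatch$(X,A)$, defined in Section 6, which takes a set $A$ of slots of $X$ and may or may not succeed. Only ProcMatch performs splits.

**Theorem 4.4.** *There is a deterministic data structure for each cluster $X$ of level $j>\ell$. At any time it is either ready or not ready, and if it is ready then $N_X\le2|X|$. It supports two operations.*

- *ProcPair applies when $X$ is ready. It receives $s$ positive and $s$ negative tokens on slots of $X$, with at most $16$ on each slot, and it takes time $\tilde O(s)$. It either declines, or returns at least $3s/4$ disjoint pairs of opposite tokens. The pairs can be joined by a collection of walks in $G[D_X]$ of norm at most $\alpha\sqrt{N_X}/(\Lambda\tau_j)$.*
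- *ProcRepair applies when $X$ is not ready. It makes at most one call to ProcMatch$(X,A)$.*

*Within one epoch, the sum of $s$ over declined requests is $\tilde O(N_X)$, and so is the sum of $|A|$ over successful calls. The time spent outside ProcPair and ProcMatch is nearly linear in the sum of $N_X$, the number of slot additions and removals, and the sizes $|A|$ of all calls.*

A cluster of level at most $\ell$ is always ready. Its slots lie at a single vertex, so it pairs all tokens by empty walks.

We prove the norm bound in Theorem 4.4 by induction on the level. For a cluster of level $j$, Sections 5 and 6 use this bound only at levels up to $j-\ell$. Section 7 then establishes it at level $j$.

## 5 The Relaxation Procedure

Procedure ProcRelax runs either on a cluster $X$ of level $j>\ell$, with *top level* $t=j-\ell$, or on $X=\Omega$, with $t=J$. Let $\tau=\tau_t$. In this section, a *subcluster* is a cluster of level at most $t$ that is contained in $X$. Only subclusters are split during the run, so $\varphi_X$ stays fixed.

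The input gives each $v\in V(X)$ a *supply function* $\sigma_v:\mathbb R\to\mathbb R$, with Lipschitz constant at most $Q\tau^2\omega(v)$. Starting from $x=0$, the procedure increases
$$\Phi(x)=\sum_{v\in V(X)}\int_0^{x_v}\sigma_v(y)\,dy-\frac12\mathcal E_X(x).$$

Define the flow from $u$ to $v$ on an edge $e=(u,v)$ to be $w_e^X(x_u-x_v)$. The gradient $r^*$ of $\Phi$ is the supply minus the net outflow. Let $r$ be the same vector, computed after each supply and each edge flow is rounded toward zero to a multiple of $\tau$. Then $|r(v)-r^*(v)|\le2\tau\omega(v)$.

For a subcluster $C$, let $\psi_C=\varphi_C/\varphi_X$ on $V(X)$. These functions sum to $1$ at each level. If $e=(u,v)$ and $0<\varphi_X(v)\le\varphi_X(u)$, then
$$\pi_e^X\big(\psi_C(u)-\psi_C(v)\big)=\big(\varphi_C(u)-\varphi_C(v)\big)-\psi_C(u)\big(\varphi_X(u)-\varphi_X(v)\big).$$
So, for a present or past subcluster $C$ of level $i$, Lemma 4.2 gives
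$$\pi_e^X\,\nabla_e\psi_C\le2g_i(e).\tag{2}$$

### 5.1 Steps.

An atom $a\subseteq X$ at a vertex $v$ has *share* $r_a=r(v)\psi_a(v)$. For a subcluster $C$ of level $i$, let $q_i(C)=\sum_{a\subseteq C}\lfloor r_a/\tau_i\rfloor$. We call $C$ *violated* if $|q_i(C)|>5|C|$. A *step* on $C$ adds $\pm\psi_C/(Q\tau_i)$ to $x$, with the sign of $q_i(C)$.

**Lemma 5.1.** *A step on a violated subcluster $C$ increases $\Phi$ by at least $|C|/Q$.*

**Proof.** We have $|\tau_iq_i(C)-\langle r^*,\psi_C\rangle|\le3\tau_i|C|$, so the first-order gain is at least $2|C|/Q$. By (2) and Lemma 4.2, $\mathcal E_X(\psi_C)\le Q\tau_i^2|C|$. The Lipschitz constants of the supplies on $V(C)$ sum to at most $Q\tau_i^2|C|$ as well. So the second-order loss is at most $|C|/Q$. ∎

### 5.2 Tokens and the Main Loop.

For each level $0\le i\le t$, we keep an integer $p_i\in[-5,5]$ on every slot of $X$. It is zero initially, and on newly created slots. When no subcluster is violated, we can *synchronize*: we change the $p_i$ by the fewest unit changes so that they sum to $q_i(C)$ on each subcluster $C$ of level $i$.

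For $1\le i\le t$, let $\xi_i$ equal $\lfloor r_a/\tau_i\rfloor-2\lfloor r_a/\tau_{i-1}\rfloor\in\{0,1\}$ on the first slot of each atom $a$, and zero elsewhere. At each synchronization we set
$$d_i=2p_{i-1}+\xi_i-p_i.$$
Then $|d_i|\le16$. Since the levels are nested, $d_i$ sums to zero on each subcluster of level $i$. Since the clusters of level $0$ are atoms, summing over the slots of an atom $a$ and telescoping gives
$$\sum_{i=1}^t\tau_id_i(a)=\tau\lfloor r_a/\tau\rfloor-\tau p_t(a).\tag{3}$$

We represent $d_i$ by $|d_i|$ *tokens of level $i$* on each slot, with the sign of $d_i$. Each lineage has a batch stack for its tokens, private to this run, and tokens are settled in pairs. A new token is pending. When a settled token is deleted, its partner becomes pending. When a subcluster is divided, the tokens of the light part move to its new stack as pending items, and their partners become pending too.

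The procedure repeats the following loop.

1. While some subcluster is violated, take a step on it.
2. Synchronize. If no token is pending, stop.
3. Choose a subcluster $C$ with pending tokens. If $C$ is not ready, call ProcRepair on it. Otherwise, make an attempt on its stack using ProcPair.

In Step 3, the pending tokens of $C$ are equally divided between the two signs, as ProcPair requires.

A repair may start another run of ProcRelax, with a smaller top level. So at most $\lambda$ runs are active at once. Each split is recorded in all of them.

### 5.3 Analysis.

**Lemma 5.2.** *Suppose that the procedure stops. Send $\tau_i$ units of flow from the positive token to the negative token of every pair of level $i$. The net outflow at each vertex $v$ differs from $r(v)$ by at most $6\tau|X_v|$. Moreover, the pairs of level $i$ can be joined by walks of some norm $\eta_i$, where $\sum_i\tau_i\eta_i\le\sqrt{|X|}$. If the procedure runs on a cluster $X$, these walks lie in $G[D_X]$.*

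**Proof.** The first claim follows by summing (3) over the atoms at $v$. The last claim follows from Observation 4.3.

Fix a level $i$. The walks of a batch lie in the support of the first cluster of its lineage. A vertex has at most $\lambda$ atoms, so it lies in at most $\lambda^2$ such supports. Hence each edge is used by at most $\lambda^3$ of the batches now on the stacks.

A batch that was made for a cluster $C$ has squared norm at most $2\alpha^2|C|/(\Lambda\tau_i)^2$, where $|C|$ is measured at the time of the request. Each slot of $X$ is counted for at most $\lambda^2$ batches. By Cauchy–Schwarz, $(\tau_i\eta_i)^2\le2\lambda^5\alpha^2|X|/\Lambda^2\le|X|/\lambda^2$. There are at most $\lambda$ levels. ∎

**Lemma 5.3.** *Consider any initial part of a run. Let $T$ be the sum of the following quantities:*

- *the sizes $|C|$ of its steps;*
- *the sizes of the splits, the numbers of slots in light parts, and the number of slots created during this time; and*
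- *$m$ if $t=J$, and $1+\sum_v|\sigma_v(0)|/\tau$ otherwise.*

*Then there are $\tilde O(T)$ token insertions. The time spent outside ProcRepair and outside declined requests is $\tilde O(T)$.*

**Proof.** We store only nonzero values. A step on $C$ changes $r$ at no more than $2|C|$ vertices. The sums $q_i$ and the list of violated subclusters can therefore be updated in time $\tilde O(|C|)$. After a split, we update them by scanning the light parts and the atoms that were cut. The values $\xi_i$ change $\tilde O(T)$ times. It remains to bound the changes to the $p_i$.

Fix a level $i$ and two consecutive synchronizations. A subcluster $C$ whose lineage began between them needs at most $10|C|$ changes. Over the run, this adds up to $O(T)$. Any other subcluster continues a subcluster $C^\circ$ of the earlier synchronization. It needs at most as many changes as the parts that left $C^\circ$, plus the change in $q_i(C^\circ)$, where $C^\circ$ is viewed as a fixed subset of $\Omega$.

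The change in $q_i(C^\circ)$ is at most the change in $\langle r,\psi_{C^\circ}\rangle/\tau_i$, plus $O(1)$ for each atom of $C^\circ$ that was cut or whose share changed.

Now consider one step, on a subcluster $C$ of level $i'$. It changes the unrounded flow on $e$ by $w_e^X\nabla_e\psi_C/(Q\tau_{i'})$ in absolute value. At most $2\lambda$ of the functions $\psi_{C^\circ}$ are nonzero at the ends of $e$. By (2), Cauchy–Schwarz and Lemma 4.2, the total effect on all the products $\langle r,\psi_{C^\circ}\rangle$ is at most
$$\frac{2\lambda}{Q\tau_{i'}}\sum_{v\in V(C)}\sum_{e\ni v}4w_e\,g_{i'}(e)\,g_i(e)\le2\lambda\tau_i|C|.$$
The changes in supplies and in rounding errors have $\ell_1$-norm $O(\tau|C|)$. So the step causes $O(\lambda|C|)$ changes to $p_i$.

For the first synchronization, compare with the state $r=0$, $p_i=0$. The initial supplies cause $O(\sum_v|\sigma_v(0)|/\tau)$ further changes, up to a factor $\lambda$. In any case, one synchronization makes $O(m)$ changes per level.

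Each unit change needs a slot of $C$ where $p_i\ne5$, or one where $p_i\ne-5$. We find it in time $\tilde O(1)$ by comparing ranks in a balanced search tree of all slots of $C$ and in one of the excluded slots. Thus there are $\tilde O(T)$ insertions. By Lemma 3.3, the successful attempts take time $\tilde O(T)$. ∎

## 6 An Algorithm for the Matching Player

Procedure ProcMatch receives a cluster $X$ of level $j>\ell$ whose epoch has not expired, a nonempty set $A$ of its slots, and a pair $(\mu^+,\mu^-)$. This pair is either $(K,1)$ or $(2^{11},2^{17})$. We require
$$|X|\ge(1.1+6\mu^+/\mu^-)\,|A|.\tag{4}$$
The slots of $X\setminus A$ at the start of the call are called *sinks*.

**Lemma 6.1.** *ProcMatch has one of three outcomes.*

1. *It is void: more than $|A|$ slots were added to $X$ during the call.*
2. *It performs a split of $X$ of size $|A|$.*
3. *It succeeds, and returns the endpoints of at least $0.98\mu^+|A|$ walks from $A$ to sinks. At most $\mu^+$ walks start at each slot, and at most $\mu^-+7$ end at each sink. The walks lie in $G[D_X]$, and their norm is at most $4\sqrt{KN_X}/(\Lambda\tau_j)$.*

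*It runs ProcRelax once, with steps of total size at most $3QK|A|$. Apart from this run and the split, it takes time $\tilde O(T)$, where $T$ is as in Lemma 5.3.*

**Proof.** Here $\tau=\tau_{j-\ell}=\Lambda\tau_j$. We run ProcRelax on $X$. Each slot of $A$ at $v$ contributes $\tau\mu^+\chi(3-\tau y)$ to $\sigma_v(y)$, and each sink at $v$ contributes $-\tau\mu^-\chi(\tau y)$. The Lipschitz constant is at most $K\tau^2\lambda\omega(v)\le Q\tau^2\omega(v)$.

A slot of $A$ contributes at most $3\mu^+$ to $\Phi$. A sink contributes at most $0$, and at most $-\mu^-/2$ if $\tau x_v\ge1$. So $\Phi\le3\mu^+|A|$, and Lemma 5.1 bounds the total size of the steps.

Assume that the run has stopped and the call is not void. Since $\Phi(x)\ge0$, we have $\mathcal E_X(x)\le6\mu^+|A|$, and at most $6\mu^+|A|/\mu^-$ sinks have $\tau x>1$. Let $A'$ be the set of slots of $A$ with $\tau x\le2$.

**Case 1: $|A'|<0.99|A|$.** At most $(6K+2)|A|\le8K|A|$ current slots of $X$ have $\tau x>1$. By (4), at least $|A|/10$ slots have $\tau x\le1$. Choose $\theta\in\{1,1+1/B,\dots,2-1/B\}$ such that at most $8K|A|/B$ slots have $\theta<\tau x<\theta+1/B$. The function $z=\chi(B(\tau x-\theta))$ on $V(X)$ satisfies (S1)–(S3) with $s=|A|$. We perform this split.

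**Case 2: $|A'|\ge0.99|A|$.** We form a directed network with an integral flow, measured in units of $\tau$. It contains the nonzero rounded edge flows. For each pair of level $i$, it also contains an arc that carries $\tau_i/\tau$ units from the positive token to the negative one. By Lemma 5.2, the net outflow at $v$ is at least
$$\mu^+|A'\cap X_v|-\mu^-\cdot(\text{number of sinks at }v)-7|X_v|.$$
The network has $\tilde O(T)$ arcs. Using dynamic trees [ST83], we cancel its flow cycles in time $\tilde O(T)$. This preserves integrality and net outflows, and only decreases arc flows.

Place $\mu^+$ pebbles on each slot of $A'$, and process the vertices in topological order. At each vertex, forward as many pebbles as the flows on the outgoing arcs allow. We keep the pebbles in balanced trees that support splitting and joining, so each arc costs time $\tilde O(1)$.

By the bound on the net outflow, the pebbles that remain at $v$ can be assigned to its slots with at most $\mu^-+7$ on each sink, and at most $7$ on any other slot. Discard those that are not on sinks. There are at most $14|A|$ of them, so at least $0.98\mu^+|A|$ pebbles survive.

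Replace each pair arc on the route of a pebble by its walk from Lemma 5.2. Since $w^X\le w$, the edge flows have energy at most $\mathcal E_X(x)$. So $\tau$ times the norm of the resulting walks is at most $\sqrt{6K|A|}+\sqrt{|X|}$. This is at most $4\sqrt{KN_X}$, because $|A|\le2N_X$ and $|X|\le4N_X$. ∎

While a call on $X$ is running, the only changes to $X$ are additions of slots, apart from the split that may end the call.

## 7 The Lazy Cut-Matching Game – Proof of Theorem 4.4

Fix an epoch of a cluster $X$ of level $j$. Write $N=N_X$, and let $X_0$ be the set of slots of $X$ at the start of the epoch. We say that a collection of walks has *cost* at most $y$ if it lies in $G[D_X]$ and has norm at most $y\cdot4\sqrt{KN}/(\Lambda\tau_j)$. The walks of one successful call to ProcMatch have cost at most $1$.

### 7.1 Data Structures.

**Bridging.** Suppose that we have disjoint groups of slots of $X_0$, each of size $2^i$, and a nonempty set $Y$ of groups with $2^i|Y|\le N/2$. Suppose also that
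$$|X_0\setminus X|+(\text{number of slots of }X\text{ in no group})\le2^i|Y|/1000.\tag{5}$$
To *bridge* $Y$, we call ProcMatch with $(\mu^+,\mu^-)=(2^{11},2^{17})$, where $A$ consists of the slots of $X$ in the groups of $Y$. Condition (4) holds, since $|A|\le N/2$ and $|X|\ge(1-\nu)N$.

If the call succeeds, then by (5) at least $0.9\mu^+2^i|Y|$ of its walks end in groups outside $Y$. A group starts at most $\mu^+2^i$ walks, and it ends at most $65\mu^+2^i$. Choosing walks greedily, we obtain a matching of at least $|Y|/100$ edges between $Y$ and the other groups.

**The backbone.** We first build a graph on $X_0$, starting with no edges. Suppose that its largest component has fewer than $(1-\beta')N$ slots. Then some union $Y$ of components has $\beta'N\le|Y|\le N/2$. We bridge $Y$, using single slots as groups, and add the matching. Condition (5) holds because $\nu\le\beta'/1000$. By Lemma 3.1, at most $200\lambda/\beta'$ of these calls succeed.

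Once there is a component with at least $(1-\beta')N$ slots, we list its slots in the depth-first order of a spanning tree. Consecutive slots are joined by *backbone walks*, which together use each tree edge at most twice. Their total cost is at most $400\lambda/\beta'$.

**Blocks.** Let $2^I$ be the largest power of two that is at most $\max\{1,\beta'N\}$. Shorten the list to a multiple of $2^I$, leaving at least $(1-2\beta')N$ slots. For each *rank* $0\le i\le I$, divide the list into $n_i$ consecutive *$i$-blocks* of $2^i$ slots. Then $N/2\le2^in_i\le N$ and $n_I\le2/\beta'$. Any two slots of a block are connected by the backbone walks within that block.

A block is *dead* if it, or a block containing it, has had more than half of its slots removed from $X$. By considering maximal dead blocks, we see that dead blocks cover at most $2\nu N$ slots until the epoch expires. So at most $4\nu n_i$ of the $i$-blocks are dead.

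For each rank $i$, we keep a multigraph $Z_i$ on the $i$-blocks, which is a union of matchings obtained by bridging. We also keep a set $U_i$ of *bad* blocks. Both are initially empty. A block is *good* if it is neither dead nor bad. We maintain three invariants.

- **(I1)** $Z_i$ consists of at most $\Delta$ matchings.
- **(I2)** At most $|U_i|/2000$ edges of $Z_i$ join $U_i$ to good blocks.
- **(I3)** $|U_i|\le(1/2+\beta)n_i$.

**Homes.** The *items* of rank $0$ are the current slots of $X$. The items of rank $i\ge1$ are the $i$-blocks that are not dead. Each item needs a *home*, which is a good block of the same rank. A good block is its own home.

The other items of rank $i$ are managed by a batch stack, in which settled means having a home. When a block stops being good, all items that had it as their home become pending. A newly added slot is pending. The items of one batch will always receive distinct homes. So a good block is the home of at most $\lambda$ items.

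### 7.2 Procedure ProcRepair.

The procedure executes the first of the following cases that applies. The cluster is ready if none applies.

**Case 1: the epoch has expired.** Start a new epoch.

**Case 2: the blocks have not been built.** Build them if there is a large enough component. Otherwise make one bridging call for the backbone.

**Case 3: $|U_i|\ge\beta n_i$ for some $i$.** Let $Y$ be the smaller of $U_i$ and its complement. By (I3), $|Y|\ge\beta n_i$ and $|U_i|\le2|Y|$. We bridge $Y$, using the $i$-blocks as groups. Condition (5) holds, since $(2\beta'+\nu)N\le\beta N/2000$. If the call succeeds, we add the matching $F$ to $Z_i$, and we *reset* rank $i$: we empty $U_i$, and discard the stack of rank $i$ together with the homes it assigned.

Before $F$ is added, (I1) and (I2) bound the number of edges of $Z_i$ that leave $Y$ by
$$\frac{|U_i|}{2000}+4\nu n_i\Delta\le\frac{|Y|}{400}\le\frac{|F|}4.$$
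So Lemma 3.1 applies to $Z_i$. Each matching has at least $\beta n_i/100$ edges. Hence there are at most $200\ln n_i/\beta\le\Delta$ matchings, and (I1) is preserved.

**Case 4: some item is pending.** Take the smallest rank $i$ that has a pending item, and make an attempt on its stack. Let $P$ be the set of pending items after the pops, let $s=|P|$, and let $A$ be the set of slots of $X$ in these items. Then $2^{i-1}s\le|A|\le2^is$. Each slot of $A$ is in a bad $i$-block, in a dead block, or outside the list, so $|A|\le2\beta N$. Thus (4) holds for $(\mu^+,\mu^-)=(K,1)$, and we call ProcMatch with these parameters.

Suppose that the call succeeds. The *entry* of a sink $y$ is $y$ itself if $i=0$. Otherwise it is the $i$-block that contains the rank-$0$ home of $y$. An entry is an item of rank $i$, and each item is the entry of at most $\lambda2^i$ sinks.

Discard the walks whose entry lies in $P$. There are at most $8\lambda2^is$ of them. For any other walk, its *target* is the home of its entry. A block is the target of at most $8\lambda^22^i$ walks. Choose a maximal set of walks with distinct starting items and distinct targets. Each chosen walk gives its starting item its target as a home.

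Suppose that $u$ items of $P$ remain without a home. If every slot of $A$ started $K$ walks, these items would start at least $K2^{i-1}u$ walks. At most $0.02K2^is$ of those walks are missing. Each of the others was discarded, or has the target of a chosen walk. Therefore
$$K2^{i-1}u\le0.02K2^is+16\lambda^22^is.$$
This gives $u\le s/4$, so the attempt is successful.

**Claim 7.2.1.** *For each rank, the items that have homes can be joined to their homes by walks, called routes, of total cost $O(\lambda^4+\lambda^3/\beta')$. Here a block is represented by its first slot.*

**Proof.** Consider an item that is settled by a walk ending at a sink $y$. Its *first leg* follows the backbone inside the item, and then this walk. If $i\ge1$, the leg continues along the current rank-$0$ route of $y$, and then along the backbone inside the entry of $y$. The route of the item is its first leg, followed by the current route of that entry.

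Every leg on a route belongs to the batch of its item or to a batch below it, so that batch is still on the stack. This remains true if the item for which the leg was made has since been deleted. All routes that use a given leg end at the same home, so at most $\lambda$ routes use it. The total cost is therefore at most $\lambda^2$ times the largest cost of the first legs of one batch.

For rank $0$, the first legs of a batch cost at most $1$. For higher ranks, the starting items, sinks and entries in one batch are distinct. So the first legs cost at most $1+\lambda^2+800\lambda/\beta'$. ∎

### 7.3 Procedure ProcPair.

Let $i^*$ be the least rank with $n_{i^*}<2s$, or $I$ if there is no such rank. Then $n_{i^*}\le2s/\beta'$. First, move every token to the rank-$0$ home of its slot. Each good $0$-block now holds at most $16\lambda$ tokens of each sign.

For $i=0,\dots,i^*-1$, treat the two signs separately. Run ProcPush in the subgraph of $Z_i$ induced by the good blocks, with all capacities equal to $1$, and drop the stuck tokens. Move each remaining token to the $(i+1)$-block that contains it, which is not dead, and then to the home of that block. Each good $(i+1)$-block receives at most $2\lambda$ tokens of each sign.

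At rank $i^*$, drop tokens of one sign until the two signs are equally numerous. Run ProcPush on the positive tokens, where the capacity of a good block is its number of negative tokens. Pair each positive token that is not stuck with a negative token in its block.

There are at most $2\lambda$ runs. In each of them, at most $R=2s/\beta'$ blocks are full, so the total time is $\tilde O(s)$.

**Success.** If at most $s/(8\lambda)$ tokens are stuck in every run, we return the pairs. There are at least $3s/4$ of them. Their walks consist of routes, walks of edges of the graphs $Z_i$, and backbone walks inside blocks.

Each route is used at most $32$ times. In each run, an edge of $Z_i$ is used at most $\kappa$ times, and a block is visited $O(\lambda+\Delta\kappa)$ times. The edges of $Z_i$ have total cost at most $\Delta$. So the total cost is bounded by a polynomial in $\lambda$, $1/\beta'$, $\Delta$ and $\kappa$. We define $\alpha$ to be $4\sqrt K$ times this bound. It does not depend on $\Lambda$, as Section 3.4 requires.

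**Failure.** Suppose that more than $s/(8\lambda)$ tokens are stuck in a run at rank $i$. We stop, and let $S$ be the set given by Lemma 3.2. By the choice of $\kappa$, the set $S$ initially held at least $s/(16\lambda)$ tokens. So $|S|\ge s/(256\lambda^2)$. At most $5s/(c\lambda^2)$ edges join $S$ to the other good blocks.

If $i<i^*$, then each block of $S$ holds a token, and so $|S|\le s\le n_i/2$. If $i=i^*$, then the good blocks outside $S$ have more than $s/(8\lambda)$ unused capacity. So there are at least $s/(256\lambda^2)$ of them too. In this case we replace $S$ by the smaller of the two sides.

In both cases $s/(256\lambda^2)\le|S|\le n_i/2$, and at most $|S|/2000$ edges join $S$ to the other good blocks. We add $S$ to $U_i$ and decline the request. This preserves (I2). It preserves (I3) because $|U_i|<\beta n_i$ when the cluster is ready.

### 7.4 Running Time Analysis.

By (I1), each rank is reset at most $\Delta$ times in an epoch. Consider a period between resets of rank $i$.

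At most $n_i$ blocks join $U_i$ in this period. So the requests that are declined at rank $i$ have total size at most $256\lambda^2n_i$.

Each block stops being good at most once in the period, and this makes at most $\lambda$ items pending. At rank $0$, there are $O(N)$ further insertions before the epoch expires: the items pending at the start of the period, and the new slots. So there are $O(\lambda n_i)$ insertions. By Lemma 3.3, the successful calls in Case 4 have total size $\sum|A|=O(\lambda^22^in_i)=O(\lambda^2N)$.

There are $\tilde O(1)$ successful bridging calls in the epoch, each with $|A|\le N$. Preparing a bridging call takes time $\tilde O(N)=\tilde O(|A|)$. Preparing a call in Case 4, and processing the output of any call, take time $\tilde O(|A|)$. Dead blocks are detected with one counter per block, and each block dies at most once. This completes the proof of Theorem 4.4. ∎

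## 8 The Laplacian Solver – Proofs of Theorems 2.2 and 2.1

### 8.1 Proof of Theorem 2.2.

We initialize the hierarchy, run ProcRelax on $\Omega$ with $t=J$ and constant supplies $\sigma_v=b_v$, and return $x$. In this run, $r^*=b-Lx$ and
$$\Phi(x)=b^\top x-\tfrac12x^\top Lx\le\tfrac12\|L^+b\|_L^2\le18m.$$

**Running time.** The following bounds hold for every finite initial part of the execution, so they also prove termination.

1. By Lemma 4.1 and Observation 4.3, all splits, light parts, new slots and epochs have total size $\tilde O(m)$.
2. The calls to ProcMatch have total size $\sum|A|=\tilde O(m)$. For successful calls, this follows from Theorem 4.4 and item 1. For calls that end in a split, it follows from item 1. A void call is charged to the slots created during it, and each slot is created during at most $\lambda$ calls. At most $\lambda$ calls are unfinished.
3. The steps of all runs of ProcRelax have total size $\tilde O(m)$. The outermost run contributes at most $18Qm$ by Lemma 5.1. Each other run contributes at most $3QK|A|$ by Lemma 6.1.
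4. The quantities $T$ of Lemma 5.3 sum to $\tilde O(m)$ over all runs. Indeed, each change of the hierarchy is seen by at most $\lambda$ runs, and the initial supplies of an inner run contribute $O(K|A|)$.
5. By Theorem 4.4 and items 1 and 2, the declined requests and the remaining work of the pairing data structures take time $\tilde O(m)$.

Together with Lemmas 5.3 and 6.1, these items account for all the work. The running time is $\tilde O(m)$.

**Error.** When the outermost run stops, Lemma 5.2 gives a flow of energy at most $|\Omega|\le4m$. Its net outflow differs from $b-Lx$ by a vector $y$ with $\sum_vy_v=0$ and $\|y\|_1\le8\tau_J|\Omega|\le1/n$. By Thomson's principle and (1),
$$\|x-L^+b\|_L=\|L^+(b-Lx)\|_L\le2\sqrt m+1\le3\sqrt m.\qquad∎$$

### 8.2 Proof of Theorem 2.1.

Assume that $b\ne0$. Start with $x=0$, and let $\delta$ be a power of two with $\|b\|_1\le\delta<2\|b\|_1$. We maintain the invariant $\|x-L^+b\|_L\le6\delta\sqrt m$, which holds initially by (1).

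In each round, we apply Theorem 2.2 to $(b-Lx)/\delta$, add $\delta$ times its output to $x$, and halve $\delta$. This preserves the invariant. By the lower bound in (1), $O(\log(mW/\epsilon))$ rounds suffice. ∎

## 9 Further Applications

A symmetric matrix $A$ is *diagonally dominant* if $A_{ii}\ge\sum_{j\ne i}|A_{ij}|$ for all $i$.

**Corollary 9.1.** *Let $A$ be a symmetric diagonally dominant matrix with no zero row and $m$ nonzero entries, all of them integers of absolute value at most $W$. Given $b$ in the image of $A$ and $0<\epsilon\le1/2$, a deterministic algorithm computes $x$ with $\|x-A^+b\|_A\le\epsilon\|A^+b\|_A$ in time $\tilde O(m\log(1/\epsilon))$.*

**Proof.** We use the standard reduction of [Gre96]; see also [KOSZ13]. Create two vertices $i^+,i^-$ for each index $i$, and the following edges.

- If $A_{ij}<0$, add $(i^+,j^+)$ and $(i^-,j^-)$, with weight $|A_{ij}|$.
- If $A_{ij}>0$ and $i\ne j$, add $(i^+,j^-)$ and $(i^-,j^+)$, with weight $A_{ij}$.
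- Add $(i^+,i^-)$ with weight $\frac12(A_{ii}-\sum_{j\ne i}|A_{ij}|)$, if this is positive.

The Laplacian of this graph maps $(x,-x)$ to $(Ax,-Ax)$, and it commutes with exchanging the two copies. We solve the system with right-hand side $(b,-b)$ by applying Theorem 2.1 to each component, after multiplying both sides by $2$. If the result is $(x^+,x^-)$, we return $(x^+-x^-)/2$. Projecting onto vectors of the form $(x,-x)$ does not increase the error. ∎

**Corollary 9.2.** *Given $G$, a vector $b$ with $\sum_vb_v=0$, and $0<\epsilon\le1/2$, a deterministic algorithm computes a flow with net outflow exactly $b$, whose energy is at most $1+\epsilon$ times the minimum, in time $\tilde O(m\log(1/\epsilon))$.*

**Proof.** Apply Theorem 2.1 with error $\epsilon'=\epsilon/(6n^{3/2}\sqrt{mW})$. Send flow $w_e(x_u-x_v)$ on each edge $e=(u,v)$, and route $b-Lx$ on a spanning tree. By (1), the square root of the energy is at most $(1+\epsilon'+\epsilon'n^{3/2}\sqrt{mW})\|L^+b\|_L\le(1+\epsilon/3)\|L^+b\|_L$. ∎

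## References

- [BFM+04] M. Brezina, R. Falgout, S. MacLachlan, T. Manteuffel, S. McCormick, J. Ruge. Adaptive smoothed aggregation (αSA). *SIAM J. Sci. Comput.*, 2004.
- [BS80] J. Bentley, J. Saxe. Decomposable searching problems I: Static-to-dynamic transformation. *J. Algorithms*, 1980.
- [CGL+20] J. Chuzhoy, Y. Gao, J. Li, D. Nanongkai, R. Peng, T. Saranurak. A deterministic algorithm for balanced cut with applications to dynamic connectivity, flows, and beyond. FOCS 2020.
- [Chu23] J. Chuzhoy. A distanced matching game, decremental APSP in expanders, and faster deterministic algorithms for graph cut problems. SODA 2023.
- [Gre96] K. Gremban. *Combinatorial preconditioners for sparse, symmetric, diagonally dominant linear systems.* PhD thesis, Carnegie Mellon University, 1996.
- [HJPW23] M. Henzinger, B. Jin, R. Peng, D. Williamson. A combinatorial cut-toggling algorithm for solving Laplacian linear systems. ITCS 2023.
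- [HRW17] M. Henzinger, S. Rao, D. Wang. Local flow partitioning for faster edge connectivity. SODA 2017.
- [JS21] A. Jambulapati, A. Sidford. Ultrasparse ultrasparsifiers and faster Laplacian system solvers. SODA 2021.
- [KKOV07] R. Khandekar, S. Khot, L. Orecchia, N. Vishnoi. On a cut-matching game for the sparsest cut problem. Technical report, UC Berkeley, 2007.
- [KMP11] I. Koutis, G. Miller, R. Peng. A nearly-$m\log n$ time solver for SDD linear systems. FOCS 2011.
- [KMP22] R. Kyng, S. Meierhans, M. Probst Gutenberg. Derandomizing directed random walks in almost-linear time. FOCS 2022.
- [KOSZ13] J. Kelner, L. Orecchia, A. Sidford, Z. Allen-Zhu. A simple, combinatorial algorithm for solving SDD systems in nearly-linear time. STOC 2013.
- [KRV09] R. Khandekar, S. Rao, U. Vazirani. Graph partitioning using single commodity flows. *J. ACM*, 2009.
- [KS16] R. Kyng, S. Sachdeva. Approximate Gaussian elimination for Laplacians: fast, sparse, and simple. FOCS 2016.
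- [LRW25] J. Li, S. Rao, D. Wang. Congestion-approximators from the bottom up. SODA 2025.
- [LS25] J. Li, T. Saranurak. Local Sherman's algorithm for multi-commodity flow. arXiv:2501.10632.
- [LV26] J. Li, T. Vaughn. Deterministic spectral sparsification in almost-linear time for dense graphs. arXiv:2608.13910.
- [MPY26] S. Meierhans, M. Probst Gutenberg, Y.-C. Yeh. Dynamic connectivity, minimum spanning tree, and 2-edge connectivity with polylogarithmic worst-case update time. arXiv:2610.00491.
- [Pen16] R. Peng. Approximate undirected maximum flows in $O(m\operatorname{polylog}(n))$ time. SODA 2016.
- [She13] J. Sherman. Nearly maximum flows in nearly linear time. FOCS 2013.
- [ST83] D. Sleator, R. Tarjan. A data structure for dynamic trees. *J. Comput. Syst. Sci.*, 1983.
- [ST03] D. Spielman, S.-H. Teng. Solving sparse, symmetric, diagonally-dominant linear systems in time $O(m^{1.31})$. FOCS 2003.
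- [ST04] D. Spielman, S.-H. Teng. Nearly-linear time algorithms for graph partitioning, graph sparsification, and solving linear systems. STOC 2004.
- [SW19] T. Saranurak, D. Wang. Expander decomposition and pruning: faster, stronger, and simpler. SODA 2019.
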